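# Dynamic near-neighbor search needs $\Omega((\log n/\log\log n)^2)$ probes, even without obliviousness

Claude

*Autonomous unpublished manuscript*

## Abstract

Larsen, Malkin, Weinstein and Yeo gave an $\Omega((\log n/\log\log n)^2)$ cell-probe lower bound for dynamic approximate near-neighbor search in dimension $\Theta(\log n)$, for statistically oblivious data structures. We prove this bound for all data structures. It holds for the decision version, with insertions only, error probability $1/3$, amortized expected costs, and every constant approximation factor. The best previous bound for unrestricted data structures in this dimension was at most logarithmic. The main tool is a sampled inclusion–exclusion formula that simulates queries without knowing which memory cells have changed.

## 1. Introduction

### Problem and model

In dynamic $(c,r)$-ANN, points of $\{0,1\}^d$ are inserted one at a time. A query $q$ must be answered NEAR if some inserted point is within Hamming distance $r$ of $q$. It must be answered FAR if all inserted points are at distance greater than $cr$. Each query of each fixed operation sequence must be answered correctly with probability at least $2/3$. Lower bounds for this problem also apply when a near point must be reported.

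We use the cell-probe model of [LMWY20] without its privacy requirement. Cells and addresses have $w\ge\log n$ bits, and logarithms are to base 2. A probe reads a cell and may overwrite it. Computation is free, as is access to a random string and to $m\ge1$ bits of persistent client memory.

We measure costs on the sequence

$$\mathrm{insert}(x_1),\ \mathrm{query}(q_1),\ \dots,\ \mathrm{insert}(x_n),\ \mathrm{query}(q_n),\tag{1}$$

where all $2n$ points are independent and uniform. A data structure has *insertion time* $t_u\ge 1$ and *query time* $t_q$ if, in expectation, the insertions make at most $nt_u$ probes in total and the queries make at most $nt_q$. Worst-case, expected and amortized time bounds all imply such bounds.

### Previous results

**Oblivious ANN.** The main theorem of Larsen, Malkin, Weinstein and Yeo [LMWY20] is

$$t_q=\Omega\!\left(\frac{d\log(n/m)}{\log^2(wt_u)}\right)$$

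for some constant $c$. It concerns statistically oblivious data structures that report a near point, make no errors, and have worst-case insertion time $t_u$. In their main setting, $d=\Theta(\log n)$, it gives $\Omega((\log n/\log\log n)^2)$ time per operation.

**Unrestricted ANN.** To our knowledge, the best bounds are still those inherited from the static problem. Panigrahy, Talwar and Wieder [PTW08, PTW10] proved $\Omega(\log n/\log\log n)$ for bounded error and near-linear space. Wang and Yin [WY14] and Yin [Yin16] proved $\Omega(d/\log(sw/nd))$ for error-free structures with $s$ cells. For $d=\Theta(\log n)$, these bounds are at most logarithmic. A polynomial dynamic bound is known for the restricted class of low-contention structures [PTW10].

**Other dynamic problems.** Larsen [Lar12] proved $\Omega((\log n/\log\log n)^2)$ for a problem with long answers. For one-bit answers, Larsen, Weinstein and Yu [LWY18] proved $\tilde\Omega(\log^{3/2}n)$. Ko [Ko26a, Ko26b, Ko26c] recently reached $\Omega((\log n/\log\log n)^2)$ for multiphase problems and the problems they reduce to. In his communication game, the player holding the query sends a whole probe transcript to the player holding the updates. An ANN query in dimension $O(\log n)$ fits inside such a message, so that method does not directly apply here.

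### The new result

**Theorem 1.** There is an absolute constant $\delta>0$ such that the following holds for all sufficiently large $n$. Let $c\ge1$, $d\ge8\log n$ and $r=d/(4c)$. Every data structure for dynamic $(c,r)$-ANN with

$$\log(wt_u)\le\delta\min\{\log(n/m),\ (\log n)/c\}\tag{2}$$

satisfies

$$t_q\ \ge\ \delta\,\frac{\log n\cdot\log(n/m)}{c\,\log^2(wt_u)}.$$

In particular, for constant $c$, $w=\operatorname{polylog}n$ and $m\le n^{1-\Omega(1)}$,

$$\max(t_u,t_q)=\Omega\big((\log n/\log\log n)^2\big).$$

For $d=\Theta(\log n)$, this is the trade-off of [LMWY20] **with the obliviousness hypothesis removed**. It also allows one-bit answers, constant error, amortization and any constant approximation factor.

The theorem improves the best unrestricted bound almost quadratically. To our knowledge, it is the first super-logarithmic bound for unrestricted ANN in logarithmic dimension. It covers computationally oblivious and differentially private structures as special cases. It also applies to Euclidean ANN, with $c^2$ in place of $c$.

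**Larger dimensions.** For $d=\omega(\log n)$, the bound stated in [LMWY20] grows with $d$, and ours does not. With bounded error, such growth is impossible in general: when $w\ge d$, locality-sensitive hashing [IM98] uses $\tilde O(n^{1/c})$ probes regardless of $d$. We do not settle whether the factor $d$ holds for unrestricted error-free structures.

**Independence from [LMWY20].** We use no lemma of that paper, and one of its steps appears to need further justification. Lemma 3.8 of the arXiv version drops the conditioning on the secret random string $R$ when bounding the information carried by addresses. However, probing the address $(j,x_j\oplus R_j)$ leaks nothing to the server, while revealing $x_j$ to anyone who knows $R$.

### Overview

We build on geometric scales and a random query time [FS89], cell sampling and the shattering of noisy neighborhoods [PTW10], and the combination of scales with sampling [Lar12].

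The known obstacle is that a simulator who sees a sample of the changed cells cannot distinguish an unchanged cell from a changed, unsampled one. In [LWY18] this is handled with Chebyshev polynomials, at a loss of $\sqrt{\log n}$. Our proof avoids that loss in three steps.

1. **Rank cells by how often they are read** (Section 3). Classifying cells by probability, rather than by the time of the last write, is in the spirit of [AHR98]. We find a scale $N$ at which, after revealing a few popular cells, *every* set of roughly $N$ addresses receives few reads from a random query. Call this number $\tau$.

2. **Truncate inclusion–exclusion** (Section 4). We test whether a simulated path missed a changed cell by inclusion–exclusion. At each level we set aside the addresses that are popular among the surviving terms. The remaining weight then decays geometrically, so $O(\tau+1)$ levels suffice. The set-aside addresses that recur in independent trials form one small set, to which step 1 applies. Few of the others have changed, so those can be listed. This is the main new ingredient.

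3. **Use the geometry** (Section 5). The resulting estimator concentrates on the noisy neighborhood of a point. A message of $o(N)$ bits would then distinguish $N$ inserted points from fresh random points, which is impossible.

## 2. Preliminaries

Fix $\varepsilon\in(0,1/2]$; we will take $\varepsilon=1/(8c)$. Let $\nu_z$ be the distribution obtained by flipping each bit of $z\in\{0,1\}^d$ independently with probability $\varepsilon$. For a distribution $\nu$, write $\nu(\phi)=\mathbb E_{q\sim\nu}\phi(q)$. The symbols $\mathbb E_q$ and $\Pr_q$ refer to uniform $q$.

**Fact 2.** If $Q\subseteq\{0,1\}^d$ has density $\pi$ and $y$ is uniform, then $\mathbb E_y[\nu_y(Q)^2]\le\pi^{1+\varepsilon}$.

*Proof.* Let $\theta=1-2\varepsilon$. The hypercontractive inequality $\|T_\theta\phi\|_2\le\|\phi\|_{1+\theta^2}$ for the noise operator $T_\theta$ [OD14, Chapter 9] gives the bound $\pi^{2/(1+\theta^2)}$. Moreover, $2/(1+\theta^2)\ge1+(1-\theta^2)/2\ge1+\varepsilon$. ∎

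**Fact 3.** Let $X=(x_1,\dots,x_N)$ consist of independent uniform points, and let $Z$ be jointly distributed with $X$. Let $J\in[N]$ and $y\in\{0,1\}^d$ be uniform and independent of $(X,Z)$. Then $(Z,x_J)$ and $(Z,y)$ have total variation distance at most $\sqrt{I(Z;X)/N}$.

*Proof.* Independence gives $\sum_jI(Z;x_j)\le I(Z;X)$. Apply Pinsker's inequality for each $j$, and average using concavity of the square root. ∎

We reduce the dynamic problem to the following static object.

**Definition 4.** An *$(N,b,\tau)$-scheme* has word size $w\le b$ and a fixed *base memory* $B$. For each $X\in(\{0,1\}^d)^N$, it specifies:

- an advice string $A=A(X)$ of a fixed length at most $N/b$;
- a memory $M=M(X)$ that differs from $B$ exactly on a set $C=C(X)$ of at most $bN$ addresses.

For each advice string $A$ and query $q$, it specifies a decision tree $\mathcal T_{A,q}$. The tree reads at most $b$ cells, repeats no address on a path, and outputs 0 or 1. Let $f_X(q)$ be the output of $\mathcal T_{A(X),q}$ on $M(X)$. We require:

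> **Load condition.** For every $X$ and every set $W$ of at most $b^8N$ addresses, this execution reads at most $\tau$ addresses of $W$ in expectation over uniform $q$.

The *gap* of the scheme is

$$\mathbb E_X\mathbb E_qf_X(q)-\mathbb E_{X,J}\,\nu_{x_J}(f_X),$$

where $X$ and $J\in[N]$ are uniform.

**Proposition 5.** Let $N$ be sufficiently large and let $b\ge\log N$ be an integer. If

$$(\tau+1)\log b\le10^{-7}\varepsilon\log N,$$

then every $(N,b,\tau)$-scheme has gap at most $0.1$.

All $o(1)$ terms below are uniform in the other parameters.

## 3. Proof of Theorem 1 from Proposition 5

Put $\lambda=\log(wt_u)$ and $\varepsilon=1/(8c)$. Suppose the conclusion of the theorem fails. Then $t_q\le\log^2n$. Define

$$b=\lceil w^3t_u\rceil,\qquad N_i=\lceil\sqrt{nm}\,\rceil\, b^{9i},$$

and let $k$ be the largest integer with $N_k\le n/2$. We have $\log b\le4\lambda$. For small enough $\delta$, condition (2) gives

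$$k\ge\frac{\log(n/m)}{100\lambda}\ge1.$$

**Choosing a scale.** Choose $T$ uniformly from $\{\lfloor n/2\rfloor+1,\dots,n\}$, and run sequence (1) until just before the query $q_T$. That query makes at most $2t_q$ probes in expectation.

Given $T$, the random string and the client memory, each possible next query is a decision tree. Cut it off after $b$ probes. Let it output 1 if it has finished with the answer FAR, and 0 otherwise. By remembering its own reads and writes, it can be made read-only with no repeated address.

For each address, consider the probability over uniform $q$ that this tree reads it on the current memory. Sort these probabilities as $\pi_1\ge\pi_2\ge\cdots$, breaking ties by address and padding with zeros. Let

$$\sigma_i=\sum_{N_{i-1}<j\le N_{i+1}}\pi_j\qquad(1\le i\le k).$$

Each $j$ occurs in at most two of these sums, and $\mathbb E\sum_j\pi_j\le2t_q$. Hence some fixed $i$ has $\mathbb E\sigma_i\le4t_q/k$. Set

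$$N=N_i,\qquad\tau=400t_q/k.$$

Let $X$ be the last $N$ points inserted before $q_T$, and let $B$ be the memory just before the first of them is inserted. Let $\Xi$ consist of $T$, the random string, the earlier inserted points, and $q_1,\dots,q_{T-1}$. Then $\Xi$ determines $B$, and $X$ is uniform and independent of $\Xi$.

Call $(\Xi,X)$ *good* if $\sigma_i\le\tau$ and the current memory differs from $B$ in at most $bN$ cells. The first requirement fails with probability at most $0.01$.

For the second requirement, each insertion–query round is among the last $N$ rounds for at most $N$ values of $T$. These rounds therefore make at most $2N(t_u+t_q)$ probes in expectation. By Markov's inequality, the requirement fails with probability at most $2(t_u+t_q)/b=o(1)$.

**The scheme.** Fix $\Xi$. One advice bit records whether $(\Xi,X)$ is good. If it is not, set $M=B$ and let all trees output 0 without reading anything.

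If it is good, let $M$ be the current memory. The advice also contains the client memory, together with the addresses and contents of the $N_{i-1}$ highest-ranked cells. Its length is

$$1+m+2wN_{i-1}\le N/b.$$

Use the trees above, answering reads of the listed cells from the advice.

Since $b^8N\le N_{i+1}-N_{i-1}$, any set of at most $b^8N$ addresses now receives at most $\sigma_i\le\tau$ reads in expectation. Thus every $\Xi$ yields an $(N,b,\tau)$-scheme.

**Its gap.** By Hoeffding's inequality, a uniform query is within distance $cr=d/4$ of some inserted point with probability at most $ne^{-d/8}=o(1)$. It is cut off with probability at most $2t_q/b=o(1)$. Averaging also over $\Xi$, we get

$$\mathbb E\,\mathbb E_qf_X(q)\ge2/3-0.01-o(1).$$

Now replace $q_T$ by a noisy copy of a uniformly chosen point $x_J$ of $X$. By the Chernoff bound, this query is farther than $r=2\varepsilon d$ from $x_J$ with probability at most $e^{-\varepsilon d/3}$. This is $o(1)$, because (2) gives $\varepsilon d\ge(\log n)/c\ge\log\log n$.

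The modified operation sequence is independent of the random string, and $f_X(q)=1$ implies that the data structure answers FAR. Hence

$$\mathbb E\,\nu_{x_J}(f_X)\le1/3+o(1).$$

Some $\Xi$ therefore gives a scheme with gap at least $0.3$.

On the other hand, $N\ge\sqrt n$ and $b\ge\log N$. The assumed upper bound on $t_q$ and condition (2) give

$$(\tau+1)\log b=O\!\left(\frac{t_q\lambda^2}{\log(n/m)}+\lambda\right)=O\!\left(\frac{\delta\log n}{c}\right)=O(\delta\varepsilon\log N).$$

For small enough $\delta$, this contradicts Proposition 5. ∎

## 4. Simulating a scheme from a short message

Fix a scheme satisfying the hypotheses of Proposition 5. Set

$$h=\lceil100\tau\rceil+1,\qquad g=12h,\qquad p=b^{-9},\qquad\Gamma=b^{140h}.$$

Since $h\le102(\tau+1)$, the hypotheses imply

$$g+1\le b,\qquad\Gamma^{46}\le N^{\varepsilon/2}.\tag{3}$$

Both $b$ and $\Gamma$ tend to infinity with $N$.

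### 4.1 Candidate paths

Fix $X$, and hence $A$, $M$ and $C$. For a set $L$ of addresses, write

$$\chi(L)=\mathbf 1[L\cap C=\emptyset].$$

A root-to-leaf path $u$ of $\mathcal T_{A,q}$ specifies a value for each address it reads. Let $S(u)$ be the set of addresses where this value differs from that in $B$. Let $L(u)$ be the set of its other addresses.

Call $u$ a *candidate* if $|S(u)|\le h$ and its values on $S(u)$ agree with $M$. Let $\mathcal U(q)$ be the set of candidates for $q$. Candidates for different queries are regarded as distinct. We use three observations.

- **(C1)** A candidate $u$ is the true execution if and only if $\chi(L(u))=1$. The true execution is a candidate if and only if it reads at most $h$ cells of $C$.
- **(C2)** A candidate for $q$ is determined by the steps at which its values differ from $B$. Hence $|\mathcal U(q)|\le(b+1)^h\le b^{2h}$.
- **(C3)** Given $A$ and the contents of $M$ on a set $V$, one can list all candidates with $S(u)\subseteq V$.

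Let $P(q)$ be the set of all addresses on candidates for $q$. Then $|P(q)|\le b^{2h+1}\le\Gamma$. Define

$$H=\{a:\Pr\nolimits_q[a\in P(q)]>N^{-1/2}\}.$$

By (3), $|H|\le\Gamma\sqrt N\le N/b^3$. For a distribution $\nu$ on queries, define the collision probability

$$\operatorname{col}_X(\nu)=\Pr_{q,q'\sim\nu}\big[P(q)\cap P(q')\not\subseteq H\big],$$

where $q$ and $q'$ are independent.

**Lemma 6 (simulation).** There is a random variable $Z$, consisting of coins independent of $X$ and a message determined by $X$ and the coins, with the following properties. It determines real functions $\hat f$ and $\rho\ge0$ on queries. Together with $X$, it determines a function $\tilde f$.

- **(a)** For uniform $X$, $I(Z;X)=O(N/b)$.
- **(b)** Always $0\le\tilde f\le f_X$ and $\mathbb E_q[f_X(q)-\tilde f(q)]\le0.02$.
- **(c)** For every $X$, $\mathbb E_{\rm coins}\mathbb E_q\rho(q)\le1/b$.
- **(d)** For every $X$ and every distribution $\nu$ not depending on the coins,

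$$\mathbb E_{\rm coins}\Big[\big(|\nu(\hat f)-\nu(\tilde f)|-\nu(\rho)\big)_+\Big]\le\Gamma^2\sqrt{\operatorname{col}_X(\nu)}.$$

Here $(t)_+=\max(t,0)$. The rest of this section proves the lemma. Unless stated otherwise, expectations are over the coins, with $X$ fixed.

### 4.2 Samples and popular addresses

A *sample* is a set $V=H\cup V'$, where the coins put each address into $V'$ independently with probability $p$. Its weights are

$$\omega(a)=\begin{cases}1,&a\in H,\\ \mathbf 1[a\in V']/p,&a\notin H,\end{cases}\qquad\quad\omega(S)=\prod_{a\in S}\omega(a).$$

The weights of distinct addresses are independent, have mean 1, and vanish outside $V$.

A *trial* consists of independent samples $V_0,\dots,V_g$, with weights $\omega_0,\dots,\omega_g$. It defines nonnegative measures $\mu_0,\dots,\mu_g$ on the set of all candidates, and address sets $W_0,\dots,W_{g-1}$. Writing $\|\mu\|=\sum_u\mu(u)$, set

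$$\mu_0(u)=2^{-d}\,\omega_0(S(u)),$$

and, for $0\le l<g$,

$$W_l=\Big\{a:\sum_{u:\,a\in L(u)}\mu_l(u)>\frac{\|\mu_l\|}{b^2N}\Big\},$$

$$\mu_{l+1}(u)=\mu_l(u)\sum_{a\in(L(u)\cap C)\setminus W_l}\omega_{l+1}(a).\tag{4}$$

For fixed $X$, both $\mu_l$ and $W_l$ depend only on $V_0,\dots,V_l$. Since $|L(u)|\le b$, we have $|W_l|\le b^3N$. Thus the *popular set* $W=\bigcup_{l<g}W_l$ has at most $b^4N$ addresses.

The measures decay geometrically:

$$\mathbb E\big[\|\mu_{l+1}\|\ \big|\ V_0,\dots,V_l\big]=\sum_{a\in C\setminus W_l}\ \sum_{u:\,a\in L(u)}\mu_l(u)\le\frac{|C|\,\|\mu_l\|}{b^2N}\le\frac{\|\mu_l\|}{b}.$$

By (C2), $\mathbb E\|\mu_0\|\le b^{2h}$. Therefore

$$\mathbb E\|\mu_g\|\le b^{2h-g}=b^{-10h}.\tag{5}$$

Run one *main* trial and $b^4$ *auxiliary* trials, all independent. From now on, $V_l,\omega_l,\mu_l,W_l$ and $W$ refer to the main trial. Let $W^*$ be the union of the popular sets of the auxiliary trials. Then $|W^*|\le b^8N$. For fixed $X$, the set $W^*$ is independent of the main trial.

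If an address lies in $W$ with probability $\xi$, it lies in $W\setminus W^*$ with probability $\xi(1-\xi)^{b^4}\le b^{-4}$. Hence

$$\mathbb E\,|C\cap(W\setminus W^*)|\le N/b^3.\tag{6}$$

### 4.3 The message

The message contains the advice $A$ and the set $H$. It also lists the address and contents of every cell of $C$ that lies in a sample of some trial, or in $W\setminus W^*$.

By (3) and (6), the expected number of listed cells is at most

$$|H|+(b^4+1)(g+1)\,p\cdot bN+N/b^3\le4N/b^3.$$

Each listed cell and each address of $H$ takes $O(w)=O(b)$ bits. The message therefore has a prefix-free encoding of expected length $O(N/b)$. The coins are independent of $X$, so **(a)** follows.

A receiver who knows $Z$ knows $M$ on every sample, because an unlisted sampled cell has its base contents. By (C3), the receiver can compute $\mu_0$ in every trial. The sum in (4) involves only $C\cap V_{l+1}$, so the receiver can then compute all the measures and popular sets. In particular, $Z$ determines $W$, $W^*$ and $C\cap(W\setminus W^*)$.

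### 4.4 Truncated inclusion–exclusion

Order the addresses numerically, and let $L_{<a}=\{a'\in L:a'<a\}$. For every set $L$ and every $l<g$,

$$\chi(L)=\chi(L\cap W_l)\Big(1-\sum_{a\in L\cap C}\chi(L_{<a})\Big).\tag{7}$$

Indeed, both sides equal 1 if $L\cap C$ is empty. Otherwise exactly the least element of $L\cap C$ contributes to the sum, and both sides equal 0.

Define a sampled version of this recursion by $e_g(L)=0$ and

$$e_l(L)=\chi(L\cap W_l)\Big(1-\sum_{a\in L\cap C}\omega_{l+1}(a)\,e_{l+1}(L_{<a})\Big).\tag{8}$$

If $L$ is disjoint from $W^*$, then $Z$ determines $e_0(L)$. The first factor in (8) requires only $C\cap(W\setminus W^*)$, and the sum involves only $C\cap V_{l+1}$.

Subtract (7) from (8). With $E_l=e_l-\chi$, we get $E_g=-\chi$ and

$$E_l(L)=-\chi(L\cap W_l)\sum_{a\in L\cap C}\Big[(\omega_{l+1}(a)-1)\,\chi(L_{<a})+\omega_{l+1}(a)\,E_{l+1}(L_{<a})\Big].\tag{9}$$

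To unroll this, consider a sequence $(a_1,\dots,a_l)$, and put $L^0=L$ and $L^j=L_{<a_j}$. Call the sequence an *$l$-chain* of $L$ if

$$a_j\in L^{j-1}\cap C\quad\text{and}\quad\chi(L^{j-1}\cap W_{j-1})=1\qquad(1\le j\le l).$$

These conditions imply $a_j\notin W_{j-1}$. The set of $l$-chains depends only on $V_0,\dots,V_{l-1}$.

Repeated application of (9) gives

$$e_0(L)=\chi(L)+\sum_{l=1}^g\Delta_l(L)+R(L),\tag{10}$$

where

$$\Delta_l(L)=(-1)^l\sum_{l\text{-chains}}\omega_1(a_1)\cdots\omega_{l-1}(a_{l-1})\,\big(\omega_l(a_l)-1\big)\,\chi(L_{<a_l}),$$

$$R(L)=(-1)^{g+1}\sum_{g\text{-chains}}\omega_1(a_1)\cdots\omega_g(a_g)\,\chi(L_{<a_g}).$$

Given $V_0,\dots,V_{l-1}$, the variable $\Delta_l(L)$ has mean zero and depends only on $V_l\cap(L\setminus H)$. For $|L|\le b$, we also have

$$|\Delta_l(L)|\le(b/p)^g=b^{120h},\qquad|R(L)|\le\prod_{l=1}^g\ \sum_{a\in(L\cap C)\setminus W_{l-1}}\omega_l(a).\tag{11}$$

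### 4.5 The estimator

Let $\mathcal U^+(q)$ consist of the candidates $u\in\mathcal U(q)$ that output 1 and satisfy $|L(u)\cap W^*|\le h$. Define

$$\tilde f(q)=\sum_{u\in\mathcal U^+(q)}\chi(L(u)).$$

By (C1), $0\le\tilde f\le f_X$. Moreover, $\tilde f(q)=f_X(q)$ unless the true execution reads more than $h$ cells of $C$ or more than $h$ cells of $W^*$. Both sets have size at most $b^8N$. By the load condition and Markov's inequality, this happens for at most a $2\tau/h\le0.02$ fraction of queries. This proves **(b)**.

For $u\in\mathcal U^+(q)$, put

$$\alpha(u)=\omega_0(S(u))\ \omega_0(L(u)\cap W^*)\ \chi(L(u)\cap W^*).$$

Then

$$0\le\alpha(u)\le p^{-h}\omega_0(S(u))\le p^{-2h}.\tag{12}$$

Define

$$\hat f(q)=\sum_{u\in\mathcal U^+(q)}\alpha(u)\,e_0(L(u)\setminus W^*),\qquad\rho(q)=p^{-h}\,2^d\sum_{u\in\mathcal U(q)}\mu_g(u).$$

The weight $\alpha(u)$ vanishes unless both $S(u)$ and $L(u)\cap W^*$ lie in $V_0$. In that case the receiver can list $u$ and evaluate $\alpha(u)$. Hence $Z$ determines $\hat f$ and $\rho$.

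By (5), $\mathbb E\,\mathbb E_q\rho(q)\le b^{9h-10h}\le1/b$. This proves **(c)**.

Substituting (10) into the definition of $\hat f$ gives

$$\hat f(q)-\tilde f(q)=\sum_{l=0}^gD_l(q)+\sum_{u\in\mathcal U^+(q)}\alpha(u)\,R(L(u)\setminus W^*),\tag{13}$$

where

$$D_0(q)=\sum_{u\in\mathcal U^+(q)}\chi(L(u))\,\big(\omega_0(S(u))\,\omega_0(L(u)\cap W^*)-1\big),$$

$$D_l(q)=\sum_{u\in\mathcal U^+(q)}\alpha(u)\,\Delta_l(L(u)\setminus W^*)\qquad(1\le l\le g).$$

By (4), (11) and (12), the last sum in (13) has absolute value at most $\rho(q)$. By (C2), (11) and (12),

$$|D_l(q)|\le b^{2h}\,b^{18h}\,b^{120h}=\Gamma\qquad(0\le l\le g).$$

Fix $l$, and condition on the auxiliary trials and on $V_0,\dots,V_{l-1}$. Then $D_l(q)$ has mean zero. For $l=0$, this uses the disjointness of $S(u)$ and $L(u)$. Also, $D_l(q)$ depends only on $V_l\cap(P(q)\setminus H)$.

It follows that $D_l(q)$ and $D_l(q')$ are conditionally independent whenever $P(q)\cap P(q')\subseteq H$. Thus

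$$\mathbb E\big[\nu(D_l)^2\big]\le\Gamma^2\operatorname{col}_X(\nu).$$

Apply Cauchy–Schwarz, and sum over the $g+1\le\Gamma$ values of $l$ in (13). This proves **(d)** and completes the proof of Lemma 6. ∎

## 5. Proof of Proposition 5

Let $X$, $J$ and $y\in\{0,1\}^d$ be uniform, and independent of each other and of the coins. By Lemma 6(a) and Fact 3,

$$(Z,x_J)\ \text{ and }\ (Z,y)\ \text{ have total variation distance }o(1).\tag{14}$$

To apply Lemma 6(d), we need few collisions around both $y$ and $x_J$. For $y$ this follows from hypercontractivity. The point $x_J$ is correlated with the memory, so for it we show that many collisions could be detected from $Z$.

**Lemma 7.** For both $z=y$ and $z=x_J$,

$$\Pr\big[\operatorname{col}_X(\nu_z)>2\Gamma^{-6}\big]=o(1).$$

*Proof.* Let $P_0(q)\subseteq P(q)$ be the set of addresses on candidates $u\in\mathcal U(q)$ with $S(u)\subseteq V_0$. Say that a point $z$ is *flagged* if some $a\notin H$ satisfies

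$$\Pr_{q\sim\nu_z}[a\in P_0(q)]\ge\Gamma^{-22}.$$

By (C3), whether $z$ is flagged is determined by $(Z,z)$.

*Flags are rare.* Fix $X$. Put $\pi(a)=\Pr_q[a\in P(q)]$ and $\pi_z(a)=\Pr_{q\sim\nu_z}[a\in P(q)]$. Both functions sum to at most $\Gamma$. By Fact 2, the definition of $H$, and (3),

$$\mathbb E_y\sum_{a\notin H}\pi_y(a)^2\le\sum_{a\notin H}\pi(a)^{1+\varepsilon}\le\Gamma N^{-\varepsilon/2}\le\Gamma^{-45}.$$

If $y$ is flagged, then $\sum_{a\notin H}\pi_y(a)^2\ge\Gamma^{-44}$. So $y$ is flagged with probability at most $1/\Gamma$. By (14), $x_J$ is flagged with probability $o(1)$.

*Many collisions produce a flag.* Fix any $X$ and $z$ with $\operatorname{col}_X(\nu_z)>2\Gamma^{-6}$. We show that $z$ is flagged with probability at least $1-4/\Gamma$ over the coins. Since the coins are independent of $(X,J,y)$, this proves the lemma.

Let

$$K=\{a\notin H:\pi_z(a)>\Gamma^{-14}\},\qquad Q=\{q:P(q)\cap K\ne\emptyset\}.$$

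Then $|K|\le\Gamma^{15}$. For independent $q,q'\sim\nu_z$, the sets $P(q)$ and $P(q')$ share an address outside $H\cup K$ with probability at most $\Gamma\cdot\Gamma^{-14}$. Hence $\operatorname{col}_X(\nu_z)\le\nu_z(Q)+\Gamma^{-13}$, and so $\nu_z(Q)\ge\Gamma^{-6}$.

For each $q\in Q$, fix a candidate $u$ that meets $K$. Let $a_q$ be the first address of $K$ on this path, and let $S_q$ be the part of $S(u)$ read before $a_q$. Then $|S_q|\le h$ and $S_q\subseteq P(q)\setminus K$.

Consider the path that follows $u$ until it reaches $a_q$ and takes base values from then on. It is a candidate, it contains $a_q$, and its values differ from $B$ exactly on $S_q$. Therefore

$$S_q\subseteq V_0\quad\Longrightarrow\quad a_q\in P_0(q).\tag{15}$$

Now let

$$Y=\sum_{q\in Q}\nu_z(q)\,\omega_0(S_q).$$

Its mean is $\nu_z(Q)\ge\Gamma^{-6}$. The covariance of $\omega_0(S_q)$ and $\omega_0(S_{q'})$ is zero if $S_q\cap S_{q'}\subseteq H$, and at most $p^{-h}$ otherwise. Each address of $S_q\setminus H$ lies in $P(q')$ with probability at most $\Gamma^{-14}$ over $q'\sim\nu_z$. Thus

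$$\operatorname{Var}Y\le p^{-h}\,h\,\Gamma^{-14}\le\Gamma^{-13}.$$

By Chebyshev's inequality, $Y\ge\Gamma^{-6}/2$ with probability at least $1-4/\Gamma$. In that case,

$$\nu_z\big(\{q\in Q:S_q\subseteq V_0\}\big)\ge p^hY\ge\Gamma^{-7}.$$

The address $a_q$ takes at most $\Gamma^{15}$ values, so one value accounts for at least $\Gamma^{-22}$ of this measure. By (15), $z$ is flagged. ∎

**Completing the proof.** A query drawn from $\nu_y$ is uniform and independent of $(X,Z)$. Lemma 6(c) therefore gives $\mathbb E\,\nu_y(\rho)\le1/b$. Hence $\nu_y(\rho)\le b^{-1/2}$ with probability $1-o(1)$. Since $Z$ determines $\rho$, (14) gives the same conclusion for $\nu_{x_J}(\rho)$.

Let $z$ be either $y$ or $x_J$. By Lemma 7, $\operatorname{col}_X(\nu_z)\le2\Gamma^{-6}$ with probability $1-o(1)$. Conditioned on any such $(X,z)$, the right side of Lemma 6(d) is at most $\sqrt2/\Gamma$. By Markov's inequality, with probability $1-o(1)$,

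$$|\nu_z(\hat f)-\nu_z(\tilde f)|\le b^{-1/2}+\Gamma^{-1/2}=o(1).$$

Let $F(Z,z)$ be $\nu_z(\hat f)$ clipped to the interval $[0,1]$. Since $\nu_z(\tilde f)\in[0,1]$, both choices of $z$ satisfy

$$\mathbb E\,\big|F(Z,z)-\nu_z(\tilde f)\big|=o(1).$$

Combining this with Lemma 6(b) and (14),

$$\begin{aligned}
\mathbb E\,\mathbb E_qf_X(q)&\le\mathbb E\,\nu_y(\tilde f)+0.02\\
&\le\mathbb E\,F(Z,y)+0.02+o(1)\\
&\le\mathbb E\,F(Z,x_J)+0.02+o(1)\\
&\le\mathbb E\,\nu_{x_J}(\tilde f)+0.02+o(1)\\
&\le\mathbb E\,\nu_{x_J}(f_X)+0.02+o(1).
\end{aligned}$$

The gap is at most $0.02+o(1)$, which is below $0.1$ for large $N$. This proves Proposition 5, and with it Theorem 1. ∎
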